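\documentclass[12pt]{article}

\usepackage{latexsym}
\usepackage{amsmath}

\title{Counting simplicial spheres with $n$ vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\maketitle

\begin{abstract}
We determine the number $s(n)$ of simplicial spheres with $n$ vertices
up to a logarithmic factor in the exponent: $\log s(n)$ lies between
constant multiples of $\varphi^n n^{-3/2}$ and
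$\varphi^n n^{-3/2}\log n$, where $\varphi$ is the golden ratio. The
estimates given by Kalai in 1988 leave a factor of order $n^3$. We reach
the same precision for spheres of any prescribed dimension $d-1$,
uniformly in the range $n\geq(1+\varepsilon)d$. The lower bound comes
from trigonometric polynomials vanishing on a regular polygon. The upper
bound combines random sampling with a rank estimate for the boundary
operator. It also shows that there are at most $N^{O(N/d)}$ orientable
triangulated $(d-1)$-manifolds with $N$ facets. In particular, the
exponential bound asked for by Gromov holds as soon as $d\geq\log N$.
\end{abstract}

\section{Introduction}
A \emph{simplicial $(d-1)$-sphere} is a finite simplicial complex
homeomorphic to the unit sphere of $\RR^d$. Its faces with $d$ vertices
are called \emph{facets}, and those with $d-1$ vertices are called
\emph{ridges}. The boundary of a simplicial $d$-polytope is the basic
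example. We write $s(d,n)$ for the number of simplicial $(d-1)$-spheres
with vertex set $[n]=\{1,\ldots,n\}$, and $s(n)=\sum_d s(d,n)$. By the
Upper Bound Theorem of Stanley~\cite{stanley}, such a sphere has at most
\begin{equation}
\label{eq:ubt}
F(d,n)=\binom{n-\lceil d/2\rceil}{\lfloor d/2\rfloor}
+\binom{n-\lfloor d/2\rfloor-1}{\lceil d/2\rceil-1}
\end{equation}
facets, which is the number of facets of the cyclic polytope.

The subject of this article is the growth of $s(d,n)$ and $s(n)$. When
$n\leq d+3$, all simplicial spheres are polytopal~\cite{mani}, and exact
enumeration is possible by means of Gale diagrams. This was done by
Perles for simplicial polytopes~\cite[Sect.~6.3]{grunbaum}, and by
Fusy~\cite{fusy}, correcting a formula of Lloyd, for all $d$-polytopes
with $d+3$ vertices. With more vertices no formula is known, and spheres
far outnumber polytopes, as discovered by Kalai~\cite{kalai}. For fixed
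$d\geq4$, the logarithm of $s(d,n)$ is $\Omega(n^{\lfloor d/2\rfloor})$
and $\mathcal{O}(n^{\lfloor d/2\rfloor}\log n)$. The lower bound is due
to Kalai for odd $d$ and to Nevo, Santos and Wilson~\cite{nsw} for even
$d$, see the survey~\cite{nz}.

However, most spheres with $n$ vertices have dimension proportional to
$n$, and there the known bounds are much further apart. Kalai's
construction gives a lower bound for $\log s(d,n)$ of order $F(d,n)/n^2$,
while listing the facets gives an upper bound of order $nF(d,n)$. This
was enough for his theorem $\log s(n)=2^{(0.694\ldots+o(1))n}$. We
identify the correct power of $n$:

\begin{theorem}
\label{theo:main}
There is a constant $C$, and for each $\varepsilon>0$ a constant
$c_\varepsilon>0$, such that for all $d\geq4$ and
$n\geq\max(d+4,(1+\varepsilon)d)$,
\begin{equation}
\label{eq:dn}
c_\varepsilon\,\frac{F(d,n)}{d}\ \leq\ \log s(d,n)\ \leq\
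C\,\frac{F(d,n)}{d}\,\log n .
\end{equation}
Moreover, with $\varphi=(1+\sqrt5)/2$, there is $c>0$ such that for
large $n$,
\begin{equation}
\label{eq:n}
c\,\frac{\varphi^n}{n^{3/2}}\ \leq\ \log s(n)\ \leq\
C\,\frac{\varphi^n}{n^{3/2}}\,\log n .
\end{equation}
\end{theorem}

In particular,
$$
\log\log s(n)=n\log\varphi-\tfrac32\log n+\mathcal{O}(\log\log n).
$$
The same formula holds for spheres counted up to isomorphism, since a
factor $n!$ is negligible. It is an analogue for spheres of the estimate
$n\log2-\frac32\log n+\mathcal{O}(1)$ for the double logarithm of the
number of matroids, due to Knuth~\cite{knuth} and to Bansal, Pendavingh
and van der Pol~\cite{bpp}. In Section~\ref{sec:manifolds} we extend the
formula to all connected triangulated manifolds.

For fixed $d$, the bounds~(\ref{eq:dn}) are the known ones. What is new
is that the gap stays equal to a single factor $\log n$ however large the
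dimension is. We do not remove this factor, and our bounds do not match
when $n-d=o(d)$.

The upper bound is obtained in Section~\ref{sec:facets} by counting with
respect to the number $N$ of facets. Gromov~\cite{gromov} asked whether
the number of triangulated spheres of a given dimension is at most
exponential in $N$. This is known for special classes, such as locally
constructible spheres~\cite{bz}. In general only bounds of the form
$N^{cN}$ are available, see~\cite{cp} for coloured triangulations. We
prove the bound $N^{CN/d}$ for all orientable manifolds, with an absolute
constant $C$. This does not answer Gromov's question for fixed $d$, but
it gives an exponential bound whenever $d\geq\log N$.

\paragraph{Overview of the proof of Theorem~\ref{theo:main}.}
An oriented sphere is a cycle with coefficients $\pm1$. Hence it is
enough to find, at low cost, a family of $d$-sets that contains all the
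facets and carries few cycles. Call a $d$-set \emph{heavy} if it contains
at least $d/120$ ridges of the sphere. In Section~\ref{sec:heavy} we show
that there are only $\mathcal{O}(N)$ heavy sets, and that they carry a
space of cycles of dimension $\mathcal{O}(N/d)$. The topological input is
that the links of dimension two are planar, a fact also exploited
in~\cite{cp}. The linear algebra adapts the rank bounds for design
matrices of~\cite{bdwy,dsw}.

In Section~\ref{sec:facets}, a sparse random sample of facets is used to
locate the other facets, among sets that are almost all heavy. This step
is in the spirit of the container method of Sapozhenko~\cite{sapo}. An
entropy computation bounds its cost by $\mathcal{O}((N/d)\log n)$.

The lower bound is proved in Section~\ref{sec:lower}. We sort the facets
of a cyclic polytope by the sum of their indices modulo the number of
vertices, as Graham and Sloane~\cite{gs} did for constant weight codes.
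Each residue class becomes a set of non-simplex cells in a subdivision of
a cyclic polytope of smaller dimension. These cells are triangulated
independently, and the resulting balls are assembled into a sphere. The
use of independent cells and of cones to produce many spheres goes back
to Pfeifle and Ziegler~\cite{pz} and to~\cite{nsw}.

\section{Manifolds and heavy sets}
\label{sec:heavy}
\subsection{Manifolds and cycles}
Logarithms are natural unless a base is given, and all implied constants
are absolute. By a \emph{$(d-1)$-manifold} we mean a connected pure
simplicial complex of dimension $d-1\geq1$ in which the link of every
non-empty face $G$ has the integral homology of a sphere of dimension
$d-1-|G|$. This includes all triangulations of closed connected
topological manifolds. We use the following standard properties:

\begin{description}
\item[M1:] Every ridge lies in exactly two facets. The \emph{dual graph},
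which joins two facets if they share a ridge, is connected and
$d$-regular.
\item[M2:] If $d\geq4$, the link of a face with $d-3$ vertices is a
triangulated $2$-sphere. In particular its graph is planar.
\end{description}
The bound~(\ref{eq:ubt}) holds for every manifold having the homology of
a sphere~\cite{stanley}.

For a family $\cU$ of $d$-subsets of $[n]$, let
$Z(\cU)\subseteq\RR^{\cU}$ be the space of real $(d-1)$-cycles supported
on $\cU$, each set being oriented by increasing order. It is defined by
one equation
\begin{equation}
\label{eq:cycle}
\sum_{\sigma\in\cU,\ \sigma\supset r}\pm x_\sigma=0
\end{equation}
for each $(d-1)$-set $r$. A manifold is \emph{orientable} if its facets
carry a cycle with all coefficients equal to $\pm1$. Spheres are
orientable.

\subsection{Heavy sets}
In the rest of this section, $d\geq720$ and $\Delta$ is a
$(d-1)$-manifold with vertices in $[n]$ and at most $N$ facets. For a
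$d$-subset $\sigma$ of $[n]$, not necessarily a face, let $w(\sigma)$ be
the number of ridges of $\Delta$ contained in $\sigma$. The set $\sigma$
is \emph{heavy} if $w(\sigma)\geq d/120$. Facets are heavy, since they
have $w(\sigma)=d$. For a family $\cU$ of $d$-sets, let $R(\cU)$ be the
set of ridges of $\Delta$ contained in some member of $\cU$.

\begin{lemma}
\label{lemma:planar}
For every family $\cU$ of $d$-sets,
\begin{equation}
\label{eq:planar}
\sum_{\sigma\in\cU}\binom{w(\sigma)}{3}\ \leq\ d^2\,|R(\cU)|\ \leq\
\frac{d^3N}{2}.
\end{equation}
If all members of $\cU$ are heavy, then $|R(\cU)|\geq\eta d\,|\cU|$,
where $\eta=1/(12\cdot120^3)$.
\end{lemma}
\noindent\emph{Proof:}
For a face $G$ with $d-3$ vertices, let $\Gamma_G$ be the graph formed by
the pairs $e$ such that $G\cup e\in R(\cU)$. By M2 this graph is planar.
A planar graph can be dismantled by repeatedly deleting a vertex of
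degree $j\leq5$, which removes $j$ edges and at most
$\binom j2\leq2j$ triangles. So $\Gamma_G$ has at most twice as many
triangles as edges.

The left side of~(\ref{eq:planar}) counts the pairs
$(\sigma,\{a,b,c\})$ with $\sigma\in\cU$ such that $\sigma\setminus a$,
$\sigma\setminus b$ and $\sigma\setminus c$ are three distinct ridges.
Such a pair is determined by the face $G=\sigma\setminus\{a,b,c\}$ and
the triangle $abc$ of $\Gamma_G$. The graphs $\Gamma_G$ have
$\binom{d-1}{2}|R(\cU)|$ edges in total, which gives the first
inequality. The second holds because $\Delta$ has at most $dN/2$ ridges.
Finally, $\binom w3\geq w^3/12$ for $w\geq6$, so each heavy set
contributes at least $\eta d^3$ to the sum.
$\Box$

\subsection{Cycles carried by heavy sets}
We need a scaling lemma in the style of Barthe~\cite{barthe} and
Forster~\cite{forster}, and we include its short proof.

\begin{lemma}
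\label{lemma:scaling}
Let $Z$ be a subspace of $\RR^{\cU}$ of dimension $\theta|\cU|>0$. Assume
that for every $\mathcal{G}\subseteq\cU$ the projection of $Z$ to
$\RR^{\mathcal{G}}$ has dimension at least $\theta|\mathcal{G}|$. Then
there is a positive diagonal matrix $D$ such that all diagonal entries of
the orthogonal projector onto $DZ$ are at least $\theta/2$.
\end{lemma}
\noindent\emph{Proof:}
Let $(v_\sigma)_{\sigma\in\cU}$ be the rows, written as column vectors,
of a matrix whose columns form a basis of $Z$. For $y\in\RR^{\cU}$ put
$$
f(y)=\log\det\Big(\sum_\sigma e^{y_\sigma}v_\sigma v_\sigma^{T}\Big)
-\theta\sum_\sigma y_\sigma .
$$
By the Cauchy--Binet formula, the determinant equals
$\sum_B c_B\exp(\sum_{\sigma\in B}y_\sigma)$, where $B$ ranges over the
bases among the $v_\sigma$, and the constants $c_B$ are positive.

Order $\cU$ by decreasing $y_\sigma$ and select a basis $B$ greedily. By
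assumption, $B$ contains at least $\theta j$ of the first $j$ elements,
with equality for $j=|\cU|$. Summation by parts gives
$\sum_{\sigma\in B}y_\sigma\geq\theta\sum_{\sigma\in\cU}y_\sigma$. Hence
$f$ is bounded below.

It follows that $f(y)+\frac\theta2\sqrt{1+\|y\|^2}$ attains its minimum,
and at that point $\|\nabla f\|\leq\theta/2$. Now
$\partial f/\partial y_\sigma=P_{\sigma\sigma}-\theta$, where $P$ is the
orthogonal projector onto $DZ$ for $D=\mathrm{diag}(e^{y_\sigma/2})$.
$\Box$

\begin{proposition}
\label{prop:rank}
The family $\cH$ of heavy sets satisfies
$\dim Z(\cH)\leq2\eta^{-3}N/d$.
\end{proposition}
\noindent\emph{Proof:}
Choose a non-empty $\cU\subseteq\cH$ maximizing
$\theta=\dim Z(\cU)/|\cU|$. We may assume $\theta>0$. For
$\mathcal{G}\subseteq\cU$, the projection of $Z(\cU)$ to
$\RR^{\mathcal{G}}$ has kernel $Z(\cU\setminus\mathcal{G})$, whose
dimension is at most $\theta|\cU\setminus\mathcal{G}|$. So
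Lemma~\ref{lemma:scaling} applies to $Z(\cU)$. Let $P$ be the projector
that it provides.

Let $r\in R(\cU)$, and let $t_r$ be the number of members of $\cU$
containing $r$. By~(\ref{eq:cycle}), all vectors of $DZ(\cU)$ satisfy one
linear equation involving exactly these $t_r$ coordinates. Let
$\sigma_r$ be a coordinate whose coefficient in this equation has the
largest absolute value. Applying the equation to the column $\sigma_r$ of
$P$, and then the Cauchy--Schwarz inequality, we get
$$
\frac{\theta^2}{4}\ \leq\ P_{\sigma_r\sigma_r}^2\ \leq\
\Big(\sum_{\sigma\supset r,\ \sigma\neq\sigma_r}|P_{\sigma\sigma_r}|\Big)^2
\ \leq\ t_r\sum_{\sigma\supset r,\ \sigma\neq\sigma_r}P_{\sigma\sigma_r}^2 .
$$
Two distinct $d$-sets share at most one ridge, so no entry of $P$ is used
for two different $r$. Therefore
$$
\frac{\theta^2}{4}\sum_{r\in R(\cU)}\frac1{t_r}\ \leq\
\sum_{\sigma,\sigma'}P_{\sigma\sigma'}^2=\mathrm{tr}\,P=\theta|\cU| .
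$$
On the other hand $\sum_r t_r\leq d|\cU|$, so Lemma~\ref{lemma:planar}
gives
$$
\sum_{r\in R(\cU)}\frac1{t_r}\ \geq\ \frac{|R(\cU)|^2}{d|\cU|}\ \geq\
\eta^2d\,|\cU| .
$$
Hence $\theta\leq4/(\eta^2d)$. By Lemma~\ref{lemma:planar} again,
$|\cH|\leq N/(2\eta)$, and $\dim Z(\cH)\leq\theta|\cH|$ by the choice of
$\cU$.
$\Box$

\section{Enumeration of orientable manifolds with $N$ facets}
\label{sec:facets}
A manifold is \emph{rooted} if $\{1,\ldots,d\}$ is one of its facets.
Throughout this section $n>d$ and $N>d$, as these inequalities hold for
every manifold.

\begin{theorem}
\label{theo:facets}
There is a constant $C$ such that, for all $d\geq2$, the number of rooted
orientable $(d-1)$-manifolds with vertices in $[n]$ and at most $N$
facets is at most $n^{CN/d}$.
\end{theorem}

\subsection{A first localization of the facets}
The \emph{Johnson graph} joins two $d$-subsets of $[n]$ if they share
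$d-1$ elements. We consider walks in this graph that start at
$\{1,\ldots,d\}$ and are allowed to pause. Each step has at most
$d(n-d)+1\leq n^2$ possibilities.

\begin{lemma}
\label{lemma:walk}
Consider the rooted $(d-1)$-manifolds, orientable or not, with vertices
in $[n]$ and at most $N$ facets.
\begin{itemize}
\item[(i)] There are at most $n^{4N}$ of them.
\item[(ii)] If $d\geq20$, there is a list of at most $n^{20N/d}$ families
$\cA$ of $d$-sets, each of size at most $Nn^4$, such that each of these
manifolds has all its facets in one family of the list.
\end{itemize}
\end{lemma}
\noindent\emph{Proof:}
A tour of a spanning tree of the dual graph is a walk of length at most
$2N$ visiting exactly the facets. This gives (i).

For (ii), take a maximal set $X$ of facets that contains the root and has
pairwise distances at least $3$ in the dual graph. The closed
neighbourhoods of its elements are disjoint, so $|X|\leq N/(d+1)$. Every
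facet is within distance $2$ of $X$. As the dual graph is connected, $X$
becomes connected when its elements at distance at most $5$ are joined.
So some walk of length $L=\lfloor10N/d\rfloor$ visits all of $X$. There
are at most $n^{2L}$ such walks. For each of them, let $\cA$ consist of
the $d$-sets within distance $2$ of the walk in the Johnson graph. Then
$|\cA|\leq(L+1)n^4\leq Nn^4$.
$\Box$

\subsection{Localization by a random sample}
Let $d\geq720$, and let $\Delta$ be a manifold with vertices in $[n]$
whose set $\cF$ of facets has size at most $N$. Put
$J=\lceil16\log d\rceil$, so that $24\leq J\leq d$. Let $S_1,\ldots,S_J$
be independent random subsets of $\cF$, each containing every facet
independently with probability $1/d$.

For a $d$-set $\sigma$, let $Y_j(\sigma)$ be the number of
$(d-1)$-subsets of $\sigma$ that lie in a member of
$S_1\cup\cdots\cup S_j$ other than $\sigma$. Define
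$$
\cC_j=\{\sigma:\ Y_j(\sigma)\geq j/4\}\quad\mbox{for }24\leq j\leq J,
\qquad \cC_j=\emptyset\quad\mbox{for }0\leq j<24 .
$$
The family $\cC_j$ can be computed from $S_1,\ldots,S_j$ without knowing
$\Delta$.

\begin{lemma}
\label{lemma:sample}
For $0\leq j\leq J$,
$$
\EE\,|\cF\setminus\cC_j|\leq5Ne^{-j/16}\qquad\mbox{and}\qquad
\EE\,|\cC_j|\leq3072N .
$$
The expected number of members of $\cC_J$ that are not heavy is
$\mathcal{O}(N/d)$.
\end{lemma}
\noindent\emph{Proof:}
The case $j<24$ is clear, since $e^{3/2}<5$. Let $j\geq24$. A facet other
than $\sigma$ contains at most one $(d-1)$-subset of $\sigma$. So
$Y_j(\sigma)$ is binomial, with $w(\sigma)$ trials and success
probability at most $p=2j/d$.

If $\sigma$ is a facet, there are $d$ trials, with success probability
$1-(1-1/d)^j\geq j/(2d)$. The mean is at least $j/2$, and Chernoff's
inequality gives $\PP(Y_j(\sigma)<j/4)\leq e^{-j/16}$. This proves the
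first bound.

By Lemma~\ref{lemma:planar},
\begin{equation}
\label{eq:third}
\sum_\sigma\EE\binom{Y_j(\sigma)}{3}\ \leq\
\sum_\sigma\binom{w(\sigma)}{3}p^3\ \leq\ 4j^3N .
\end{equation}
A member of $\cC_j$ has $Y_j(\sigma)\geq j/4\geq6$, hence
$\binom{Y_j(\sigma)}{3}\geq j^3/768$. This proves the second bound.

Finally, let $\sigma$ be a set that is not heavy, and write
$w=w(\sigma)$ and $u=\lceil j/4\rceil-3$. Then $wp<j/60$ and
$u\geq j/8$. As $8e/60<1/e$,
$$
\PP(\sigma\in\cC_j)\ \leq\ \binom{w}{u+3}p^{u+3}\ \leq\
\binom w3p^3\Big(\frac{ewp}{u}\Big)^{u}\ \leq\ \binom w3p^3e^{-j/8}.
$$
For $j=J$, the sum over these sets is at most
$4J^3N/d^2=\mathcal{O}(N/d)$, by~(\ref{eq:third}).
$\Box$

\subsection{The entropy computation}
\noindent\emph{Proof of Theorem~\ref{theo:facets}:}
For $d<720$ the result follows from Lemma~\ref{lemma:walk}(i). Let
$d\geq720$, and fix a family $\cA$ of the list in
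Lemma~\ref{lemma:walk}(ii). Consider the orientable manifolds with at
most $N$ facets, all belonging to $\cA$. If there are any, let $\Delta$
be one of them chosen uniformly at random. It suffices to prove that the
entropy $H(\Delta)$ is $\mathcal{O}((N/d)\log n)$.

Given $\Delta$, draw $S_1,\ldots,S_J$ as above. With $I$ denoting mutual
information, the chain rule gives
\begin{equation}
\label{eq:chain}
H(\Delta)=\sum_{j=0}^{J-1}I(\Delta;S_{j+1}\mid S_1,\ldots,S_j)
+H(\Delta\mid S_1,\ldots,S_J).
\end{equation}

\paragraph{The information in the samples.}
Given $\Delta$, the set $S_{j+1}$ is independent of the earlier samples.
So the term of index $j$ is at most the expected Kullback--Leibler
divergence of the law of $S_{j+1}$ given $\Delta$ from any law $Q$
depending only on $S_1,\ldots,S_j$. We take for $Q$ the law that includes
each $\sigma\in\cA$ independently, with probability
$$
q_\sigma=\frac1d\quad\mbox{if }\sigma\in\cC_j,\qquad
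q_\sigma=\frac1{dn^4}\quad\mbox{otherwise.}
$$
Both laws are product measures, so the divergence is a sum over
$\sigma\in\cA$. A facet in $\cC_j$ contributes $0$. A facet outside
$\cC_j$ contributes at most $(4/d)\log n$. A set that is not a facet
contributes $-\log(1-q_\sigma)\leq2q_\sigma$. The term of index $j$ is
thus at most
$$
\frac1d\Big(4\log n\cdot\EE\,|\cF\setminus\cC_j|+2\,\EE\,|\cC_j|
+\frac{2|\cA|}{n^4}\Big)\ \leq\
\frac Nd\big(20e^{-j/16}\log n+\mathcal{O}(1)\big),
$$
by Lemma~\ref{lemma:sample}. As $J=\mathcal{O}(\log n)$, the sum
in~(\ref{eq:chain}) is $\mathcal{O}((N/d)\log n)$.

\paragraph{The remaining information.}
Let $\cE=\cF\setminus\cC_J$. This is a random subset of $\cA$, whose
expected size $x$ is at most $5N/d$. Subadditivity of entropy and
concavity of the binary entropy function give
$$
H(\cE)\ \leq\ x\log\frac{e|\cA|}{x}\ \leq\ \frac{5N}{d}\log(edn^4)
=\mathcal{O}\big((N/d)\log n\big).
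$$
Once the samples and $\cE$ are known, so is the space
$Z=Z(\cC_J\cup\cE)$. Since $\Delta$ is orientable, $\cF$ is the support
of a vector of $Z$ with entries in $\{0,1,-1\}$. A vector of $Z$ is
determined by $\dim Z$ suitable coordinates, so there are at most
$3^{\dim Z}$ such vectors. Hence
$$
H(\Delta\mid S_1,\ldots,S_J)\ \leq\ H(\cE)+\log3\cdot\EE\dim Z .
$$
The members of $\cE$ are heavy, and adding one set to a family raises the
dimension of its cycle space by at most one. So $\dim Z$ is at most
$\dim Z(\cH)$ plus the number of members of $\cC_J$ that are not heavy.
By Proposition~\ref{prop:rank} and Lemma~\ref{lemma:sample},
$\EE\dim Z=\mathcal{O}(N/d)$. Together with~(\ref{eq:chain}), this
completes the proof.
$\Box$

\paragraph{Remark:}
Theorem~\ref{theo:facets} is optimal up to the value of $C$. A stacked
sphere with $n\geq2d$ vertices has $N=(d-1)(n-d)+2$ facets. By M1, an
automorphism fixing a facet pointwise is the identity. So relabelling the
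vertices outside the root gives $(n-d)!=n^{\Omega(N/d)}$ distinct rooted
spheres.

\medskip
By M1, a manifold with at most $N$ facets has at most $N+d-1\leq2N$
vertices. Taking $n=2N$ in Theorem~\ref{theo:facets} gives the following
bound.

\begin{corollary}
The number of isomorphism types of orientable $(d-1)$-manifolds with at
most $N$ facets is $N^{\mathcal{O}(N/d)}$. It is $2^{\mathcal{O}(N)}$ if
$d\geq\log N$.
\end{corollary}

\section{Construction of spheres from a regular polygon}
\label{sec:lower}
\subsection{Subdivisions of a cyclic polytope}
Fix $m\geq2$ and $\nu\geq2m+2$, and put $x_j=2\pi j/\nu$ for
$j\in\ZZ_\nu$. Let $K\subset\RR^{2m-2}$ be the convex hull of the points
$$
\big(\cos x_j,\ \sin x_j,\ \ldots,\ \cos(m-1)x_j,\ \sin(m-1)x_j\big),
\qquad j\in\ZZ_\nu .
$$
We identify these points, which are the vertices of the cyclic polytope
$K$, with their indices. Affine functions on $\RR^{2m-2}$ correspond to
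trigonometric polynomials of degree less than $m$. A non-zero
trigonometric polynomial of degree $i$ has at most $2i$ zeros in a
period. So any $2m-1$ vertices are affinely independent, and $K$ is
simplicial.

Call a trigonometric polynomial \emph{admissible} if it is non-negative
at all the $x_j$. For example,
$$
g_j(x)=\cos(\pi/\nu)-\cos(x-x_j-\pi/\nu)
$$
vanishes at $x_j$ and $x_{j+1}$, and is positive at the other $x_i$.

A subset of $\ZZ_\nu$ is \emph{sparse} if no two of its elements are
consecutive. For a sparse set $A$ of size $m$, put
$q_A=\prod_{j\in A}g_j$. This polynomial is admissible, and it vanishes
exactly on the $2m$ vertices of $A\cup(A+1)$. Its part of degree $m$ is
$2^{1-m}h_a$, where
\begin{equation}
\label{eq:top}
h_a(x)=(-1)^m\cos\Big(mx-\frac{(2a+m)\pi}{\nu}\Big),\qquad
a=\sum_{j\in A}j\in\ZZ_\nu .
\end{equation}
By Gale's evenness condition~\cite[Sect.~4.7]{grunbaum}, the sets
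$A\cup(A+1)$ are the facets of the cyclic $2m$-polytope with $\nu$
vertices. Equivalently, the $q_A$ generate the cone of admissible
polynomials of degree at most $m$. If $M_a$ denotes the number of sparse
$m$-sets with sum $a$, then
\begin{equation}
\label{eq:Ma}
\sum_{a\in\ZZ_\nu}M_a=F(2m,\nu)=\frac{\nu}{m}\binom{\nu-m-1}{m-1}.
\end{equation}

For $a\in\ZZ_\nu$, let $\cK_a$ be the regular subdivision of $K$ given by
the heights $h_a(x_j)$. Its cells are the zero sets of the admissible
polynomials whose part of degree $m$ is $h_a$. Each cell has at most $2m$
vertices. By~(\ref{eq:top}), at least $M_a$ cells have exactly $2m$
vertices, since $A\cup(A+1)$ determines $A$ when $\nu>2m$.

A cell with $2m$ vertices is the convex hull of a circuit, so it has two
triangulations without new vertices. Its proper faces are simplices, so
the choices for different cells are independent. This gives at least
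$2^{M_a}$ triangulations of $K$, which we call
\emph{$a$-triangulations}. All of them have boundary
$\Sigma=\partial K$.

\begin{lemma}
\label{lemma:disjoint}
Assume that the intervals $a+\{0,\ldots,m\}$ and $b+\{0,\ldots,m\}$ of
$\ZZ_\nu$ are disjoint. If a set $G$ of vertices lies both in a cell of
$\cK_a$ and in a cell of $\cK_b$, then $G$ is a face of $\Sigma$.
\end{lemma}
\noindent\emph{Proof:}
Suppose that $G$ contains a sparse set $\{f_1,\ldots,f_m\}$, with sum
$f$. Let $q$ be an admissible polynomial of degree $m$, with top part
$h_a$, that vanishes on $G$. Write $q$ as a positive combination of some
of the $q_A$. Each $q_A$ that occurs vanishes at $f_1,\ldots,f_m$. A pair
$\{j,j+1\}$ contains at most one $f_i$, so $A$ consists of one element
from each pair $\{f_i-1,f_i\}$. Comparing parts of degree $m$, we see
that $h_a$ is a non-negative combination of $h_{f-m},\ldots,h_f$.

In the plane spanned by $\cos mx$ and $\sin mx$, the $h_i$ are the
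consecutive vertices of a regular $\nu$-gon centred at the origin. Since
$2\pi m/\nu<\pi$, it follows that $a\in\{f-m,\ldots,f\}$. The same holds
for $b$, so $f$ lies in both intervals, a contradiction.

Hence $G$ contains no sparse set of size $m$. As $|G|\leq2m<\nu$, the set
$G$ is a union of maximal runs of consecutive elements. A run of length
$l$ contains a sparse set of size $\lceil l/2\rceil$, and is covered by
$\lceil l/2\rceil$ pairs $\{j,j+1\}$. So $G$ is covered by at most $m-1$
such pairs. The product of the corresponding $g_j$ is a non-zero
admissible polynomial of degree less than $m$ vanishing on $G$. Thus $G$
lies in a proper face of $K$.
$\Box$

\subsection{Gluing the triangulations}
\begin{proposition}
\label{prop:lower}
For $d\geq4$ and $k=n-d\geq4$,
$$
\log_2s(d,n)\ \geq\ \frac{e^{-2n/k}}{2}\cdot\frac{F(d,n)}{d}.
$$
\end{proposition}
\noindent\emph{Proof:}
Let $\ell\geq2$ satisfy $\ell(m+1)\leq\nu$, and put $a_i=a+i(m+1)$ for
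$0\leq i<\ell$. Averaging over $a$ and using~(\ref{eq:Ma}), we can choose
$a$ so that
\begin{equation}
\label{eq:average}
\sum_{i=0}^{\ell-1}M_{a_i}\ \geq\ \frac{\ell}{m}\binom{\nu-m-1}{m-1}.
\end{equation}
For each $i$ choose an $a_i$-triangulation $T_i$. By
Lemma~\ref{lemma:disjoint}, any two of the abstract complexes $T_i$
intersect exactly in $\Sigma$. Moreover their union determines each
$T_i$: the facets of $T_i$ are those facets of the union that lie in a
cell of $\cK_{a_i}$. We now distinguish two cases.

\paragraph{The number \boldmath{$d$} is odd.}
Write $d=2m-1$, and take $\nu=n$ and $\ell=2$. The complex $T_0\cup T_1$
consists of two copies of $K$ glued along their boundaries, so it is a
$(d-1)$-sphere with $n$ vertices. Since
$F(d,n)=2\binom{n-m}{m-1}$, inequality~(\ref{eq:average}) gives
$$
\log_2s(d,n)\ \geq\ \frac2m\binom{n-m-1}{m-1}
=\frac{k}{n-m}\cdot\frac{F(d,n)}{m}\ \geq\ \frac kn\cdot\frac{F(d,n)}{d}.
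$$
This is stronger than the claim, because $k/n\geq e^{-n/k}$.

\paragraph{The number \boldmath{$d$} is even.}
Write $d=2m$, and take $\ell=\lfloor n/(m+2)\rfloor\geq2$ and
$\nu=n-\ell$. Then $\ell(m+1)\leq\nu$. With new vertices
$v_0,\ldots,v_{\ell-1}$ and indices taken modulo $\ell$, define
$$
\Delta=\bigcup_{i=0}^{\ell-1}v_i*(T_i\cup T_{i+1}),
$$
where $*$ denotes the join. This complex has $n$ vertices, and it
determines the $T_i$.

To see that $\Delta$ is a sphere, replace each $T_i$ by a cone
$z_i*\Sigma$ with a new apex $z_i$. Both complexes triangulate $K$, so
they are homeomorphic by a map fixing $\Sigma$. These maps combine into a
homeomorphism of the unions, which extends to the cones with apexes
$v_i$. So $\Delta$ is homeomorphic to the join of $\Sigma$ with the cycle
$z_0,v_0,z_1,v_1,\ldots,v_{\ell-1}$, which is a $(2m-1)$-sphere.

By~(\ref{eq:Ma}) and~(\ref{eq:average}),
$$
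\log_2s(d,n)\ \geq\ \frac{\ell}{m}\binom{n-\ell-m-1}{m-1}
=\frac{\ell}{n}\,F(d,n)\prod_{i=0}^{\ell-1}\frac{k-i}{k-i+m-1}.
$$
We have $k\geq\ell(m+2)-2m\geq2\ell$. So each factor of the product is at
least $e^{-2m/k}$, and the product is at least $e^{-2n/k}$. Finally
$\ell\geq n/(2m+4)\geq n/(2d)$.
$\Box$

\paragraph{Remark:}
When $\nu=2m+2$, we have $h_{a+m+1}=-h_a$. Then $\cK_a$ and
$\cK_{a+m+1}$ are the lower and upper sides of a $d$-polytope with $d+3$
vertices, where $d=2m-1$. Its non-simplex facets correspond to the
diameters of its Gale diagram that have both ends occupied. The
construction thus extends to all $n$ a source of exponential growth that
is already visible in the diagrams counted in~\cite{fusy}.

\section{Proof of Theorem~\ref{theo:main}}
\label{sec:proof}
If $n\geq(1+\varepsilon)d$, then $n/(n-d)\leq1+1/\varepsilon$. So the
lower bound in~(\ref{eq:dn}) follows from Proposition~\ref{prop:lower}.
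For the upper bound, choose one facet of the sphere and apply
Theorem~\ref{theo:facets} with $N=F(d,n)$. This gives, for all
$n>d\geq2$,
\begin{equation}
\label{eq:upper}
\log s(d,n)\ \leq\ \log\binom nd+C\,\frac{F(d,n)}{d}\log n .
\end{equation}
When $n\geq d+4$ we have
$F(d,n)\geq\binom{\lfloor d/2\rfloor+4}{4}=\Omega(d^2)$. So the first
term, which is at most $d\log n$, is absorbed by the second. This
proves~(\ref{eq:dn}).

For~(\ref{eq:n}), consider the function
$$
g(x)=(1-x)\log(1-x)-x\log x-(1-2x)\log(1-2x).
$$
It is strictly concave on $[0,1/2]$, and attains its maximum
$\log\varphi$ at $\alpha=(5-\sqrt5)/10\approx0.276$. We always have
$\binom{n-m}{m}\leq e^{ng(m/n)}$, and by Stirling's formula
$\binom{n-m}{m}=\Theta(n^{-1/2}e^{ng(m/n)})$ for $m/n$ in a neighbourhood
of $\alpha$. Each term of~(\ref{eq:ubt}) has the form $\binom{n'-m}{m}$,
with $n-2\leq n'\leq n$ and $m\leq d/2$. Hence:
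\begin{itemize}
\item $F(d,n)=\mathcal{O}(\varphi^n/\sqrt n)$ for all $d$;
\item $F(d,n)=\Theta(\varphi^n/\sqrt n)$ for
$d=2\lfloor\alpha n\rfloor$;
\item $F(d,n)=\mathcal{O}(\psi^n)$ for $d\leq n/4$, with a constant
$\psi<\varphi$.
\end{itemize}
The lower bound in~(\ref{eq:n}) follows from~(\ref{eq:dn}) with
$d=2\lfloor\alpha n\rfloor$. For the upper bound, we
use~(\ref{eq:upper}) with the first estimate when $d>n/4$, and with the
third when $d\leq n/4$. Summing over $d$ adds at most $\log n$ to the
logarithm.
$\Box$

\section{Asymptotic enumeration of all manifolds}
\label{sec:manifolds}
Orientability was used to turn a manifold into a real cycle. In high
dimension it can be dispensed with at the cost of a second logarithm, by
passing to the links of a few vertices.

\begin{proposition}
Let $\mu(n)$ be the number of manifolds with vertex set $[n]$, of all
dimensions, orientable or not. Then
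$\log\mu(n)=\mathcal{O}(\varphi^nn^{-3/2}\log^2n)$, and therefore
$$
\log\log\mu(n)=n\log\varphi-\tfrac32\log n+\mathcal{O}(\log\log n).
$$
\end{proposition}
\noindent\emph{Proof:}
The Upper Bound Theorem applies to vertex links, so a $(d-1)$-manifold on
$[n]$ has at most $(n/d)F(d-1,n-1)$ facets. For $d\leq n/4$ this is
$\mathcal{O}(n\psi^n)$, and Lemma~\ref{lemma:walk}(i) suffices.

For $d>n/4$, the number of facets is at most some integer
$N=\Theta(\varphi^n/\sqrt n)$. Given any family of facets, some vertex
lies in at least a quarter of them. Choosing vertices greedily, we find
$\lceil4\log n\rceil$ vertices such that all but at most $N/n$ facets
contain one of them. Their links are orientable manifolds with at most
$N$ facets. By Theorem~\ref{theo:facets}, the number of ways to choose
these vertices and their links is
$\exp(\mathcal{O}((N/n)\log^2n))$.

The remaining facets form a subset of size at most $N/n$ of a family
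$\cA$ from Lemma~\ref{lemma:walk}(ii). Counting the choice of the root,
of $\cA$ and of this subset, there are at most
$2^n\,n^{20N/d}(en^5)^{N/n}$ possibilities for them. This proves the
upper bound. The second formula follows from $\mu(n)\geq s(n)$
and~(\ref{eq:n}).
$\Box$

\begin{thebibliography}{99}

\bibitem{bpp}
N.~Bansal, R.~Pendavingh and J.~van der Pol.
\newblock On the number of matroids.
\newblock {\em Combinatorica}, 35:253--277, 2015.

\bibitem{bdwy}
B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff.
\newblock Rank bounds for design matrices with applications to
combinatorial geometry and locally correctable codes.
\newblock In {\em Proc. 43rd ACM Symposium on Theory of Computing}, 2011.

\bibitem{barthe}
F.~Barthe.
\newblock On a reverse form of the Brascamp--Lieb inequality.
\newblock {\em Invent. Math.}, 134:335--361, 1998.

\bibitem{bz}
B.~Benedetti and G.~M. Ziegler.
\newblock On locally constructible spheres and balls.
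\newblock {\em Acta Math.}, 206:205--243, 2011.

\bibitem{cp}
G.~Chapuy and G.~Perarnau.
\newblock On the number of coloured triangulations of $d$-manifolds.
\newblock {\em Discrete Comput. Geom.}, 65:601--617, 2021.

\bibitem{dsw}
Z.~Dvir, S.~Saraf and A.~Wigderson.
\newblock Improved rank bounds for design matrices and a new proof of
Kelly's theorem.
\newblock {\em Forum Math. Sigma}, 2:e4, 2014.

\bibitem{forster}
J.~Forster.
\newblock A linear lower bound on the unbounded error probabilistic
communication complexity.
\newblock {\em J. Comput. System Sci.}, 65:612--625, 2002.

\bibitem{fusy}
\'E.~Fusy.
\newblock Counting $d$-polytopes with $d+3$ vertices.
\newblock {\em Electron. J. Combin.}, 13:R23, 2006.

\bibitem{gs}
R.~L. Graham and N.~J.~A. Sloane.
\newblock Lower bounds for constant weight codes.
\newblock {\em IEEE Trans. Inform. Theory}, 26:37--43, 1980.

\bibitem{gromov}
M.~Gromov.
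\newblock Spaces and questions.
\newblock {\em Geom. Funct. Anal.}, Special Volume, Part I:118--161, 2000.

\bibitem{grunbaum}
B.~Gr\"unbaum.
\newblock {\em Convex Polytopes}, second edition.
\newblock Springer-Verlag, New York, 2003.

\bibitem{kalai}
G.~Kalai.
\newblock Many triangulated spheres.
\newblock {\em Discrete Comput. Geom.}, 3:1--14, 1988.

\bibitem{knuth}
D.~E. Knuth.
\newblock The asymptotic number of geometries.
\newblock {\em J. Combin. Theory Ser. A}, 16:398--400, 1974.

\bibitem{mani}
P.~Mani.
\newblock Spheres with few vertices.
\newblock {\em J. Combin. Theory Ser. A}, 13:346--352, 1972.

\bibitem{nsw}
E.~Nevo, F.~Santos and S.~Wilson.
\newblock Many triangulated odd-dimensional spheres.
\newblock {\em Math. Ann.}, 364:737--762, 2016.

\bibitem{nz}
I.~Novik and H.~Zheng.
\newblock Neighborly spheres and transversal numbers.
\newblock arXiv:2208.02071, 2022.

\bibitem{pz}
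J.~Pfeifle and G.~M. Ziegler.
\newblock Many triangulated 3-spheres.
\newblock {\em Math. Ann.}, 330:829--837, 2004.

\bibitem{sapo}
A.~A. Sapozhenko.
\newblock On the number of connected subsets with given cardinality of
the boundary in bipartite graphs (in Russian).
\newblock {\em Metody Diskret. Analiz.}, 45:42--70, 1987.

\bibitem{stanley}
R.~P. Stanley.
\newblock The upper bound conjecture and Cohen--Macaulay rings.
\newblock {\em Stud. Appl. Math.}, 54:135--142, 1975.

\end{thebibliography}

\end{document}
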